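\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\RDS}{\R_{\mathrm{DS}}}
\newcommand{\K}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newcommand{\ve}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}\ }
\newcommand{\pf}{\smallskip\noindent Proof:\ }
\newcommand{\eop}{\hfill$\square$}

\title{The Riemann Mapping Theorem and o-minimality:\\ arbitrary angles and cusps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that one o-minimal structure defines the Riemann map of every simply connected, globally semianalytic, proper subdomain of the plane. No condition is placed on the angles of the boundary, and cusps are allowed. The same structure defines the solution of the Dirichlet problem for bounded semianalytic data. The main step is to prove that $\R_{\mathrm{an},\exp}$ remains o-minimal when one adds Ilyashenko's quasianalytic class, logarithmic terms included, together with certain sectorial functions taken along a Stokes line. In particular, the almost regular germs generate an o-minimal structure, which answers a question of Speissegger.
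\end{abstract}

\section*{Introduction}

By the Riemann Mapping Theorem, every simply connected domain $\Omega\subsetneq\C$ admits a biholomorphic map onto the unit disc or the upper half plane. We call these maps and their inverses Riemann maps. They are usually transcendental, even for polygons. One may still hope that a tame domain has a Riemann map which is tame in the sense of o-minimality.

Kaiser [9] proved this for semianalytic domains under the hypothesis that all angles at singular boundary points are irrational multiples of $\pi$. His structure is $\R_{\mathcal Q}$, which was constructed in [12] for the transition maps of non-resonant saddles. Two cases were left open, apart from special domains such as polygons. At a positive rational multiple of $\pi$, logarithms enter the asymptotic expansion. At a cusp the map is exponentially flat; its asymptotic behaviour was later determined by Kaiser and Lehner [11]. We settle both cases.

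\head{Theorem A.} {\it There is an o-minimal expansion $\RDS$ of the real field in which the Riemann maps of all simply connected, globally semianalytic domains $\Omega\subsetneq\C$ are definable.}

\medskip
Bounded semianalytic domains are globally semianalytic. The word `globally' cannot be omitted, as the domain $\{y>\sin x\}$ shows. Because of the cusps, no polynomially bounded structure, and so not $\R_{\mathcal Q}$, can replace $\RDS$.

The problem is local at the boundary. At a corner of positive angle, the Riemann map lies in Ilyashenko's quasianalytic class by [9]. In the logarithmic chart, the members of this class are examples of what we call \emph{Dulac functions}. At a cusp, the reflections in the two boundary arcs compose to a parabolic germ, and the Riemann map can be written in terms of its Fatou coordinates. The cusp points along a Stokes line of these coordinates, so the results on summable series in [4, 16] do not apply. We isolate the properties we need in the notion of a \emph{Stokes function}. Theorem A is then deduced from

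\head{Theorem B.} {\it The expansion $\RDS$ of $\R_{\mathrm{an},\exp}$ by all Dulac functions and all Stokes functions, restricted to horizontal half-strips, is o-minimal.}

\medskip
Almost regular germs are Dulac functions in the logarithmic chart. They were known to lie in a Hardy field, by Speissegger [18] and Galal, Kaiser and Speissegger [6]. Whether they generate an o-minimal structure is Question 33 in [19], and Theorem B gives a positive answer. It also extends the o-minimality of transition maps in [12] to resonant saddles. As a further application we remove the hypothesis on the angles from Kaiser's theorem on the Dirichlet problem [10, Theorem B].

\head{Theorem C.} {\it Let $\Omega\subset\C$ be a bounded semianalytic domain without isolated boundary points. The Dirichlet solution for a continuous semianalytic function on $\partial\Omega$ is definable in $\RDS$.}

\medskip
For Theorem B we have to show that a system of equations has only finitely many nonsingular solutions. Given a nonstandard solution, we arrange its large coordinates in a \emph{tower} of scales $Y_1\ll\dots\ll Y_s$. Functions are expanded first in $e^{-Y_s}$, then in $e^{-Y_{s-1}}$, and so on. A chain of Phragm\'en--Lindel\"of arguments shows that these expansions determine the function. For a suitably maximal tower, every function can be made a monomial times a unit. The solution is then the value of a function which satisfies the system identically, and this contradicts nonsingularity.

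Several of the ideas have a history. Lateral sums, cochains and their Phragm\'en--Lindel\"of theory come from the work of \'Ecalle [5] and Ilyashenko [7] on Dulac's problem; see also the relative Watson lemma in [14]. Iterated expansions on complex domains are used in [6, 18]. The OpenAI preprint [15] on limit cycles works with flags of scales, nested complex domains and weighted Cauchy corrections, and these are close in spirit to our Sections 1 and 2. The reduction of uniform finiteness to plain finiteness in Lemma 4.2 follows an idea of [15], which builds on Khovanskii [13]. We use no result of [15]. The lowering of multiplicities in Section 3 is the Tschirnhausen method, as in [2, 17]. The use of parabolic germs to study pairs of tangent arcs is classical; see [1].

After the preliminaries, Section 1 introduces the functions and the towers. Section 2 proves quasianalyticity and Section 3 monomialization. Theorem B is proved in Section 4, and Theorems A and C in Section 5.

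\head{Notation.} $\HH$ is the upper half plane and $\mathbf L$ is the Riemann surface of the logarithm. We put $f^*(w):=\overline{f(\bar w)}$. We write $a\ll b$ if $a/b\to0$, $a\sim b$ if $a/b\to1$, and $a\asymp b$ if $a/b$ and $b/a$ are bounded. For a complex Banach space $E$, $H_r(E)$ is the Banach space of bounded holomorphic $E$-valued functions on the polydisc of radius $r$, in a number of variables given by the context. In estimates, $c$, $\ve$ and $C$ are positive constants which may change.

\section*{Preliminaries}

\noindent a) {\bf Semianalytic domains} (see [2, 3]). The germ of a semianalytic plane domain at a non-isolated boundary point has finitely many components. Each lies between two half-branches, possibly equal, which have convergent Puiseux parametrizations. A bounded semianalytic function on a half-branch is a convergent Puiseux series. A plane set is globally semianalytic if it is definable in $\R_{\mathrm{an}}$. In that case the same facts hold at $\infty$, in the coordinate $1/z$.

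\medskip\noindent b) {\bf Wilkie's theorem of the complement} [21]. Consider an expansion of the ordered real field by total $C^\infty$ functions. Suppose that in every quantifier-free definable family of sets the number of connected components is uniformly bounded. Then the expansion is o-minimal.

\medskip\noindent c) {\bf Corners.} The class $\mathcal Q^{\log}$ consists of the functions which are holomorphic on a region $\{|z|<c\exp(-C\sqrt{|\arg z|})\}\subset\mathbf L$ and have an asymptotic expansion $\sum P_n(\log z)z^{\alpha_n}$. Here the $P_n$ are polynomials, $0\le\alpha_n\nearrow\infty$, and each remainder estimate holds on a region of the same shape. Let $D$ be a bounded semianalytic Jordan domain with a positive angle at $0\in\partial D$. We use two theorems of Kaiser.
\begin{itemize}
\item[(K1)] A Riemann map $\Phi\colon\HH\to D$ with $\Phi(0)=0$ extends to an element of $\mathcal Q^{\log}$ [9, Theorem 2.12].
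\item[(K2)] The Dirichlet solution for a continuous semianalytic function on $\partial D$ is, near $0$, the real part of an element of $\mathcal Q^{\log}$ [10, Theorem A].
\end{itemize}

\noindent d) {\bf Hardy fields.} A Hardy field is a field of real germs at $+\infty$ which is closed under differentiation. Its elements are eventually monotone and have limits in $[-\infty,\infty]$. Hence l'H\^opital's rule applies in both directions to germs which tend to $0$ or $\infty$ and have their derivatives in the field.

\section{Dulac functions, Stokes functions and towers}

Let
\[
Q:=\{\Re w>|w|^{2/3}\},\qquad
\Sigma_\nu:=\{w\in\mathbf L: |\arg w-\nu\pi-\tfrac\pi2|<\tfrac{3\pi}4\}\quad(\nu\in\mathbb Z).
\]
Functions on these sets need only be defined for large $|w|$.

\head{Definition 1.1.} A \emph{Dulac function} is a holomorphic function $f$ on $Q$ such that, for every $N$,
\[
f(w)=\sum_\alpha P_\alpha(w)e^{-\alpha w}+O(e^{-N\Re w})\qquad(w\to\infty\text{ in }Q),
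\]
where the sum is finite, the $\alpha$ are real and the $P_\alpha$ are complex polynomials.

\smallskip
If $\Phi\in\mathcal Q^{\log}$, then $\Phi(e^{-w})$ is a Dulac function.

\head{Definition 1.2.} A \emph{Stokes function} is the member $g=g_0$ of a family of holomorphic maps $g_\nu\colon\Sigma_\nu\cap\{|w|>R\}\to\C^d$ with the following properties.
\begin{itemize}
\item[(S1)] Uniformly in $\nu$, we have $g_\nu-g_{\nu-1}=O(e^{-c|w|})$ on $\Sigma_\nu\cap\Sigma_{\nu-1}$, and the $g_\nu$ have a common asymptotic expansion $\sum a_nw^{-\beta_n}$ with $0<\beta_n\nearrow\infty$.
\item[(S2)] $g$ extends holomorphically to $Q$ and has the same expansion there.
\item[(S3)] Near $+\infty$ we have $g^*=A(g,\mu_1,\dots,\mu_m)$. Here $A$ is holomorphic at $0$, and the $\mu_i=w^{\rho_i}e^{-\lambda_iw}$, with $\rho_i,\lambda_i\in\R$, tend to $0$.
\end{itemize}

\head{Definition 1.3.} $\RDS$ is the expansion of $\R_{\mathrm{an},\exp}$ by the real and imaginary parts of all Dulac functions and of the components of all Stokes functions. Each of them is restricted to the half-strips $\{\Re w\ge R,\ |\Im w|\le R'\}$ near which it is holomorphic.

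\medskip
Bounded analytic parameters will be handled by letting functions take values in Banach spaces.

\head{Definition 1.4.} A \emph{class} $\mathcal C$ along a filter assigns to every complex Banach space $E$ a vector space $\mathcal C(E)$ of germs of $E$-valued functions. This space contains the constants, and we require:
\begin{itemize}
\item[(C1)] $\mathcal C$ is closed under continuous linear and multilinear maps.
\item[(C2)] If $F\in\mathcal C(E)$ tends to $e\in E$, and $\Psi$ is a holomorphic map from a neighbourhood of $e$ to a Banach space, then $\Psi(F)$ belongs to $\mathcal C$.
\end{itemize}

Let $G\in\mathcal C(H_r(E))$. By these rules we may differentiate $G$ with respect to its polydisc variables, on a smaller polydisc. We may translate or rescale these variables by elements of $\mathcal C$ which tend to $0$. If $G$ tends to a map with a nonsingular zero at the origin, then the nearby zero of $G$ belongs to $\mathcal C$, by the implicit function theorem.

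For a Dulac or Stokes function $f$ we write $f[w]$ for the function $u\mapsto f(w+u)$, regarded as an element of $H_r$. The radius $r$ is arbitrary.

\head{Definition 1.5.} A \emph{tower of height $s$} consists of finitely many real coordinates, real functions $Y_1,\dots,Y_s$, a filter $\cF_s$ on the coordinate space, and a class $\K_s$ along $\cF_s$. A \emph{monomial} is a function $\m=\exp(\sum\lambda_iY_i)$ with $\lambda_i\in\R$. Its \emph{level} is the largest $i$ with $\lambda_i\ne0$. We write $\m\succ1$ if this $\lambda_i$ is positive; this orders the monomials.

Towers are built by induction. For $s=0$ there are no coordinates, $\K_0$ consists of the constants, and $Y_0:=1$. A tower of height $k-1$ is extended by a level $k$ of one of three kinds:
\begin{itemize}
\item \emph{free}: $Y_k$ is a new coordinate;
\item \emph{bound}: $Y_k=\phi_k$;
\item \emph{mobile}: $Y_k=\phi_k+\p_kv_k$, where $v_k$ is a new coordinate.
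\end{itemize}
Levels of the last two kinds are called \emph{active}. For them we require that $\phi_k\in\K_{k-1}(\C)$ is real and that $\phi_k\sim c_k\n_k$, with $c_k>0$ and a monomial $\n_k\succ1$ of level $\ell(k)<k$. We also require $\n_k\succ\n_i$ for all active $i<k$. The factor $\p_k$ is a monomial with $1\prec\p_k\preceq\n_k$.

The filter $\cF_k$ is generated by $\cF_{k-1}$, the condition $Y_k/Y_{k-1}\to+\infty$ and, in the mobile case, the condition $v_k\to0$.

An \emph{argument of level $k$} is a real linear combination $w$ of the $Y_i$ with $i\le k$ active, in which $Y_k$ has a positive coefficient. We put $\ell(w):=\ell(k)$. The class $\K_k$ is generated by $\K_{k-1}$, by $v_k$ in the mobile case, by the $e^{\lambda Y_k}$ with $\lambda\in\R$, and by all $f[w]$, where $f$ is a Dulac or Stokes function and $w$ is an argument of level $k$.

\medskip
Level $1$ is always free. A \emph{ray} is a tower in which all other levels are bound. We write $v$ for the tuple of all $v_k$, and $v_{<k}$, $v_{\ge k}$, $v_{>k}$ for its parts. The elements of $\K_s$ are real analytic germs. If a scalar $F\in\K_s$ satisfies $F\sim c\m$ with $c\neq0$, then its real powers lie in $\K_s$, by (C2).

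\head{Remark 1.6.} $\K_s$ is closed under complex conjugation, where $\bar F$ takes its values in the conjugate space. It suffices to check the generators. The conjugate of $f[w]$ is $f^*[w]$. If $f$ is a Dulac function, so is $f^*$. For a Stokes function we use (S3).

\medskip
A \emph{test curve} of a tower is given, for $t\to+\infty$, by
\[
v_k=\kappa_ke^{-t}\quad(k\text{ mobile},\ \kappa_k\in\R),\qquad
Y_k=\kappa_ke^tY_{k-1}\quad(k\text{ free},\ \kappa_k>0).
\]

\head{Lemma 1.7.} {\it
\begin{itemize}
\item[a)] $\cF_s$ has a basis of connected open sets.
\item[b)] Every test curve tends to $\cF_s$. Along it, $t,Y_1,\dots,Y_s$ form a ray, and the class of this ray contains the restrictions of the elements of $\K_s$.
\item[c)] An analytic germ along $\cF_s$ which vanishes on all test curves is zero.
\end{itemize}}

\pf a) For large $M$, define $U_M$ by $|v_k|<1/M$ for mobile $k$ and by
\[
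MY_{k-1}<Y_k<M^{k-b}\n_b
\]
for free $k$. Here $b$ is the first active level above $k$, and the upper bound is omitted unless $b$ exists and $\ell(b)<k$. The set $U_M$ belongs to $\cF_s$. By induction on $k$, the inequalities up to level $k$ enforce the conditions of $\cF_k$ as $M\to\infty$.

The interval for $Y_k$ is not empty. Indeed, the inequality $Y_{k-1}<M^{k-1-b}\n_b$ either is the preceding upper bound or follows from $\n_b/Y_{k-1}\ge e^{\ve Y_1}\ge e^{\ve M}$. So $U_M$ is an open cell.

b) Argue by induction on the level. Let $k$ be active and let $a$ be the preceding active level; put $a=0$ and $\n_a=1$ if there is none. On the curve we have $Y_{k-1}\asymp e^{(k-1-a)t}\n_a$, while $\n_k/\n_a\ge e^{\ve Y_1}$ and $Y_1=\kappa_1e^t$. Hence $Y_k\gg Y_{k-1}$. The remaining assertions follow from the definitions.

c) The convergence in b) is locally uniform in $\kappa$. By analyticity in $t$, the germ vanishes for all $t\ge T$ and all $\kappa$ in some box. For fixed $t$, the map from $\kappa$ to the coordinates is triangular and open. Now use a). \eop

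\medskip
The main result on towers concerns classes $\cS_0\subset\dots\subset\cS_s$. They are defined together with its proof, by induction on the height. Let $k\le s$ be active and put $\ell=\ell(k)$. Apply part d) of the theorem below to $\phi_k$, in the tower of height $k-1$, and add $\p_kv_k$ in the mobile case. This gives a finite sum
\[
Y_k^\flat=\sum_\alpha F_\alpha e^{-\alpha Y_\ell},\qquad F_\alpha\in\cS_{\ell-1},\qquad Y_k-Y_k^\flat\to0 .
\]
We fix these sums and define $w^\flat$ for an argument $w$ by linearity.

Let $\cS_0$ be generated by $v$; it consists of the convergent power series in $v$. For $j\ge1$ let $\cS_j$ be generated by
\begin{itemize}
\item $\cS_{j-1}$ and the $e^{\lambda Y_j}$;
\item the $f[w]$, with $f$ a Dulac function and $w$ an argument of level $j$;
\item the $g[w^\flat]$, with $g$ a Stokes function and $w$ an argument with $\ell(w)=j$.
\end{itemize}
The germs $g[w]$ and $g[w^\flat]$ differ by a translation which tends to $0$. By induction it follows that $\K_j\subset\cS_j$, that $Y_j\in\cS_{j-1}$ for active $j$, and that $\cS_s=\K_s$.

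\head{Theorem 1.8.} {\it Let $F\in\cS_j(E)$, where $j\ge1$ in a), b) and d).
\begin{itemize}
\item[a)] For every $N$ there are finitely many real $\alpha$ and $F_\alpha\in\cS_{j-1}(E)$ with
$F=\sum F_\alpha e^{-\alpha Y_j}+O(e^{-NY_j})$.
\item[b)] If $F=O(e^{-NY_j})$ for all $N$, then $F=0$.
\item[c)] If $F\ne0$, then $F=\m\,\big(a(v)+O(e^{-\ve Y_1})\big)$, with a monomial $\m$ of level at most $j$ and a convergent power series $a\ne0$.
\item[d)] If $F=O(e^{CY_\ell})$ with $1\le\ell\le j$, then a) holds with $\ell$ in place of $j$.
\end{itemize}}

\head{Remark 1.9.} Suppose that $F$ has the form in c). On a test curve with generic parameters we have $\|F\|\asymp\m e^{-nt}$, where $n$ is the order of $a$. On the other hand, every monomial $\prec1$ is $O(\exp(-\ve e^t))$ there. Hence $F=O(\m')$ implies $\m\preceq\m'$.

Put $\delta_k:=|v_{<k}|+e^{-\ve Y_1}$, and suppose that also $F=\m'(b(v_{\ge k})+O(\delta_k))$ with a convergent series $b\ne0$. Test curves with $v_{<k}=0$ then show that $\m=\m'$ and $a(0,v_{\ge k})=b$.

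\medskip\noindent
Proof of Theorem 1.8, except for b) in the case of rays:

We use induction on $s$ and then on $j$. The induction is carried out first for rays and afterwards for all towers. The case $j=0$ is clear, so let $j\ge1$.

Suppose that $F$ has expansions as in a). If one of them has a nonzero term with $\alpha<N$, then the term with the least $\alpha$ gives c) for $F$. Otherwise $F$ satisfies the hypothesis of b). So a) and b) imply c). If $F=O(e^{CY_{j-1}})$, then by Remark 1.9 no nonzero term has $\alpha<0$. In that case
\begin{equation}\label{e1}
F=F_0+R,\qquad F_0\in\cS_{j-1},\qquad R=O(e^{-\ve Y_j}).
\end{equation}
Repeating this step gives d).

For a), we show that the elements of $\cS_j$ which have expansions form a class. Rule (C1) is clear. If $F\to e$, then \eqref{e1} holds with $F_0\to e$. Rule (C2) now follows from Taylor's formula
\begin{equation}\label{e2}
\Psi(F_0+R)=\sum_{n<m}\frac1{n!}D^n\Psi(F_0)(R,\dots,R)+O(\|R\|^m).
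\end{equation}
It remains to expand the generators. For a Dulac function we use Definition 1.1 and the fact that $w\in\cS_{j-1}$. For a Stokes function, (S1) gives
\begin{equation}\label{e3}
g(w^\flat+u)=\sum_n p_n(u)\,(w^\flat)^{-\gamma_n}+O(|w^\flat|^{-N}),
\end{equation}
a finite sum with polynomials $p_n$. We have $w^\flat\sim c\n$ for a monomial $\n\succ1$ of level $j$. So the powers of $w^\flat$ have expansions by (C2), and $|w^\flat|\ge e^{\ve Y_j}$. This proves a).

For b), restrict $F$ to a test curve. The restriction lies in the class $\cS$ of the ray at the level of $Y_j$. To see this for $g[w^\flat]$, note that the restriction of $w^\flat$ and the ray's own $w^\flat$ both lie in that class and differ by $o(1)$. By b) for rays, $F$ vanishes on the curve. Lemma 1.7 c) gives $F=0$. \eop

\section{Quasianalyticity along rays}

Let $t=Y_1\ll Y_2\ll\dots\ll Y_s$ be a ray. We complete the induction by proving Theorem 1.8 b). We construct regions $D_k$ in the $Y_k$-plane, always up to bounded sets, beginning with
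\[
D_1:=\{re^{i\theta}:|\theta|\le\tfrac\pi2-r^{-1/2}\}.
\]
The following statement is proved in the same induction.
\begin{itemize}
\item[(H$_k$)] In the ray of height $k$, all elements of the classes $\cS_j$ continue holomorphically to $D_k$. They have expansions as in Theorem 1.8 a) on $D_k$, with errors $O(e^{-N\Re Y_j})$. In Theorem 1.8 c), $F/\m$ tends to the constant $a$ on $D_k$.
\end{itemize}
So we assume Theorem 1.8 and (H$_k$) for all heights $k<s$.

For such $k$, the scalars in $\K_k$ form a field. The class $\K_k$ is closed under $d/dt$, since the elements whose derivative lies in $\K_k$ form a class which contains the generators. Hence $t$ and the real elements of $\K_k(\C)$ generate a Hardy field $\cH_k$. On $D_1$ we have $|t|^n\ll e^{\ve\Re t}$. Since $D_k$ will map into $D_1$, an element of $\cH_k$ with a finite limit on the real axis has the same limit on $D_k$.

Let $2\le k\le s$. Put $Y:=Y_k\in\cH_{k-1}$, $\xi:=Y\,d/dY$ and $\eta:=\xi t$. Since $Y\ge e^{\ve t}$, the germ $\eta$ is positive and bounded. Define
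\begin{align*}
D_k&:=\{re^{i\theta}:|\theta|\le\tfrac\pi2-\eta/t^2\},\\
E_k&:=\{re^{i\theta}:-\tfrac\pi2+\eta/t\le\theta\le\tfrac\pi2+6\eta/t\},
\end{align*}
where $\eta$ and $t$ are evaluated at the real point $Y=r$. Thus $D_k$ is slightly narrower than a half plane. The region $E_k$ is slightly wider than a half plane and is tilted upwards.

\head{Lemma 2.1.} {\it
\begin{itemize}
\item[a)] As a function of $Y$, the germ $Y_{k-1}$ continues holomorphically to $D_k\cup E_k$, takes its values in $D_{k-1}$ and tends to $\infty$. If $\log Y\gg\log Y_{k-1}$, it continues to every sector of bounded opening in $\mathbf L$, and $\arg Y_{k-1}\to0$ there.
\item[b)] On $D_k$ we have $\Re Y\gg\Re Y_{k-1}$ and $\Re Y\gg|Y|^{2/3}$.
\item[c)] The function $Y(1-1/t)$ has negative real part on both sides of $D_k$. The function $Y/(t+i\pi\eta)$ has negative real part on both sides of $E_k$.
\end{itemize}}

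\pf Put $X:=Y_{k-1}$ and $\beta:=\xi\log(Y/X)\in\cH_{k-1}$. Then $0<\beta<1$. Since $Y/X\ge e^{\ve t}$, we have $\beta\ge c\eta$.

Call a positive $a\in\cH_{k-1}$ \emph{slow} if $\xi\log a\to0$, that is, if $\log a\ll\log Y$. The germ $t$ is slow. So is $\eta$: it is bounded, and $\eta\le Y^{-\ve}$ would make $t=\int\eta\,dY/Y$ bounded. Therefore $\beta$ is slow as well.

a) Starting at the real point $Y=r$, solve the equation $d\log X/d\theta=i(1-\beta)$. Along the solution, $Y=re^{i\theta}$. As long as $\theta$ is bounded and $X$ stays in $D_{k-1}$, the modulus $|X|$ changes by a bounded factor and slow germs change by factors $1+o(1)$. Hence
\begin{equation}\label{e4}
\arg X=\theta\big(1-(1+o(1))\beta(r)\big),\qquad t=t(r)+i\theta\,(1+o(1))\,\eta(r).
\end{equation}
If $\beta$ has a positive limit, then $X$ stays in a closed subsector of the right half plane for $|\theta|\le\frac\pi2+6\eta/t$. This includes the case $k=2$.

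If $\beta\to0$, then $|\arg X|\le\frac\pi2-\frac\beta2$ in the same range, because $\eta/t\ll\beta$. The margin in the definition of $D_{k-1}$ is then $\sim\eta/t^2\ll\beta$, since $X\,dt/dX=\eta/(1-\beta)$.

In both cases the solution cannot leave $D_{k-1}$. It gives a continuous right inverse of the locally biholomorphic map $X\mapsto Y$, and this is the continuation. If $\log Y\gg\log X$, then $\beta\to1$, and \eqref{e4} gives the last assertion.

b) On $D_k$ we have $\Re Y\ge cr(\frac\pi2-|\theta|)\ge cr\eta/t^2\gg r^{2/3}$. By \eqref{e4},
\[
\Re X\le CX(r)\big(\tfrac\pi2-|\theta|+\beta\big).
\]
Now $X/Y\ll1/t$, so l'H\^opital's rule gives $X\beta/Y=-\xi(X/Y)\ll\eta/t^2$. Hence $\Re X\ll\Re Y$.

c) The arguments of the two functions are
\[
\theta+(1+o(1))\,\theta\eta/t^2\qquad\text{and}\qquad\theta-(\theta+\pi+o(1))\,\eta/t .
\]
On the respective sides, they slightly exceed $\pi/2$ in absolute value, because $1<\pi/2$ and $3\pi/2<6$. \eop

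\medskip
For $D_1$, the function $t-2t^{1/2}$ has the property in c).

\head{Lemma 2.2.} {\it Let $\Delta=\{re^{i\theta}:r\ge R,\ -\theta_-(r)\le\theta\le\theta_+(r)\}$, where $\theta_\pm$ are continuous and tend to $\pi/2$. Let $Z$ be holomorphic on $\Delta$, with $\Re Z\le0$ on both sides. Suppose that
\[
|Z(Y)|\le C_0\zeta(|Y|),\qquad \Re Z(r)\ge\zeta(r)/C_0,
\]
where $\zeta(r)\le r$ and $\zeta(r)/\sqrt r$ is increasing. Let $F$ be a bounded $C^1$ function on $\Delta$ with $F(r)=O(e^{-N\zeta(r)})$ for every $N$.
\begin{itemize}
\item[a)] If $F$ is holomorphic, then $F=0$.
\item[b)] If $\bar\partial F=O(e^{-\psi(|Y|)})$ and $\psi/\zeta$ increases to $\infty$, then $F(r)=O(e^{-c\psi(cr)})$.
\end{itemize}}

\pf In case b) let $m_N:=\sup_\Delta\exp(N\Re Z-\psi/2)$, and in case a) let $m_N:=0$. The Cauchy transform $h$ of $e^{NZ}\bar\partial F$ over $\Delta$ is continuous. It is bounded by $Cm_N$, with $C$ independent of $N$.

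The function $e^{NZ}F-h$ is holomorphic and of exponential type. It is bounded on the sides of $\Delta$ and on the real axis. By the Phragm\'en--Lindel\"of principle it is bounded on both halves of $\Delta$, and hence it is bounded by its supremum on $\partial\Delta$. Therefore
\[
\|F(r)\|\le C\,(e^{CN}+m_N)\,e^{-N\zeta(r)/C_0}.
\]
Letting $N\to\infty$ gives a).

For b), choose $c_1>0$ with $C_0\zeta(c_1r)\le\zeta(r)/(2C_0)$ for large $r$. Take $N:=\psi(c_1r)/(2C_0\zeta(c_1r))$. For $|Y|\ge c_1r$ we have $N\Re Z\le\psi(|Y|)/2$. For $|Y|\le c_1r$ we have $N\Re Z\le N\zeta(r)/(2C_0)$. So $\|F(r)\|\le C\exp(-N\zeta(r)/(2C_0))$ for large $r$, which gives b). \eop

\medskip
The elements of $\cS_j$ need not continue holomorphically to $D_j$, because they involve Stokes functions of larger arguments. We replace holomorphic continuation by a weaker notion. Fix $k\le s$. Let either $\Delta=D_k$ and $J=k$, or $\Delta=E_k$ and $J=k-1\ge1$. The variable on $\Delta$ is $Y_k$. By Lemma 2.1 we have $1\ll\Re Y_1\ll\dots\ll\Re Y_J$ on $\Delta$. So the monomials of level at most $J$ are ordered by modulus on $\Delta$ as they are on the real axis.

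\head{Definition 2.3.} A \emph{lift of level $0$} is a constant. For $1\le j\le J$, a \emph{lift of level $j$} is a $C^1$ function $\tilde F$ on $\Delta$, whose restriction to the real axis lies in $\cS_j$, with the following properties.
\begin{itemize}
\item[(L1)] For every $N$ we have $\tilde F=\sum\tilde F_\alpha e^{-\alpha Y_j}+O(e^{-N\Re Y_j})$. The sum is finite and the $\tilde F_\alpha$ are lifts of level $j-1$.
\item[(L2)] If $k<s$ and $\ell(k+1)\le j$, then $\bar\partial\tilde F=O(e^{-c|\n_{k+1}|})$. Otherwise $\bar\partial\tilde F=0$.
\end{itemize}

Lifts of level $j$ are $O(e^{C\Re Y_j})$. In the first case of (L2) we have $|\n_{k+1}|\gg|Y_k|$ on $\Delta$. Hence lifts are closed under sums and multilinear maps.

\head{Lemma 2.4.} {\it Let $j\le J$, and assume Theorem 1.8 for the levels below $j$.
\begin{itemize}
\item[a)] Suppose that $F\in\cS_j$ has a lift and tends to $e$. Then $F$ has a lift $\tilde F$ which tends to $e$ on $\Delta$, such that $\Psi(\tilde F)$ is a lift for every $\Psi$ holomorphic at $e$.
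\item[b)] Every $F\in\cS_j$ has a lift of level $j$.
\end{itemize}}

\pf We use induction on $j$. The case $j=0$ is trivial.

a) Take a lift of $F$ and its expansion (L1) with $N=1$. Subtract the terms with $\alpha\le0$, and call the difference $\tilde R$. This is a lift, and $\tilde R=O(e^{-\ve\Re Y_j})$. As in \eqref{e1}, the coefficients with $\alpha<0$ vanish on the real axis, and $F_0\to e$. Let $\tilde F_0$ be the lift of $F_0$ which a) provides at level $j-1$. Then $\tilde F:=\tilde F_0+\tilde R$ is a lift of $F$ and tends to $e$. For $\Psi(\tilde F)$, property (L1) follows from \eqref{e2} and (L2) from the chain rule.

b) By a), the elements which have a lift form a class, so we only have to lift the generators. Let $f$ be a Dulac function and $w$ an argument of level $j$. By Lemma 2.1 b), $f[w]$ is holomorphic on $D_j$, and hence on $\Delta$. By (H$_{j-1}$), $w$ is a holomorphic lift of level $j-1$. So (L1) follows from Definition 1.1.

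Now let $g$ be a Stokes function and let $w$ be an argument of level $i$ with $\ell(w)=j$.

\emph{Case $i\le k$.} The germ $w^\flat$ belongs to the ray of height $i-1$. By (H$_{i-1}$), its powers are holomorphic lifts, and $w-w^\flat\to0$ on $\Delta$. If $i<k$ or $\Delta=D_k$, then $w^\flat+u\in Q$ for bounded $u$, by Lemma 2.1 b). If $i=k$ and $\Delta=E_k$, the same holds on the lower half of $E_k$, which is contained in $D_k$. On the upper half we have $w^\flat+u\in\Sigma_0$. By (S1) and (S2), $g[w^\flat]$ is holomorphic on $\Delta$ and satisfies \eqref{e3} there. So it is a lift.

\emph{Case $i>k$.} Here $k<s$ and $\ell(k+1)\le j$. The finite sum $w^\flat$ has a lift by the inductive hypothesis. By a), it has a lift $b\sim c\n_i$ all of whose real powers are lifts. We regard $b$ as $\mathbf L$-valued, so that $\arg b=\vartheta+o(1)$ with $\vartheta:=\Im\log\n_i$.

Choose a smooth function $\chi$ with support in $[-\pi/6,\pi]$ such that $\sum_\nu\chi(\vartheta-\nu\pi)=1$. Then $\chi(0)=1$. Put
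\[
\tilde g:=\sum_\nu\chi(\vartheta-\nu\pi)\,g_\nu[b].
\]
On the real axis, $\tilde g=g[w^\flat]$. By (S1), $\tilde g$ satisfies \eqref{e3} with $b$ in place of $w^\flat$, and this gives (L1).

Since $\log\n_i=O(Y_k)$, its derivative with respect to $Y_k$ is bounded on $\Delta$. So the terms of $\bar\partial\tilde g$ in which $\chi$ is differentiated add up to $O(e^{-c|b|})$, by (S1). The other terms are $O(|\bar\partial b|)$. As $\n_i\succeq\n_{k+1}$, property (L2) follows. \eop

\medskip\noindent
Proof of Theorem 1.8 b) for rays, and of (H$_s$):

Let $F\in\cS_j$ be $O(e^{-NY_j})$ for all $N$. Put $\Delta_j:=D_j$, and $\Delta_k:=E_k$ for $j<k\le s$. Take a lift of $F$ on each $\Delta_k$. After multiplying $F$ by $e^{-CY_j}$, we may assume that all these lifts are bounded.

We apply Lemma 2.2 on $\Delta_j,\Delta_{j+1},\dots$ in turn, with the functions $Z$ of Lemma 2.1 c) and the sentence following its proof. Thus $\zeta(r)=r$ on $D_j$, and $\zeta(r)=r/t$ on $E_k$. The decay hypothesis of Lemma 2.2 holds on $\Delta_j$. Suppose that it holds on $\Delta_k$. If the lift on $\Delta_k$ is holomorphic, then $F=0$; this is the case at the latest for $k=s$. Otherwise we claim that
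\begin{equation}\label{e5}
F=O(e^{-cY_{k+1}})
\end{equation}
on the real axis. Since $Y_{k+1}\gg Y_{k+1}/t$, this gives the decay hypothesis on $\Delta_{k+1}$. Write $\n:=\n_{k+1}$, as a function of $Y=Y_k$.

\emph{Case 1: $\log\n=O(\log Y)$.} Then $k\ge2$, and $\xi\log\n\in\cH_{k-1}$ is bounded. Hence $|\n(Y)|\asymp\n(|Y|)$ on $\Delta_k$, and $\n(cr)\asymp\n(r)$. Lemma 2.2 with $\psi=c\n$ gives \eqref{e5}.

\emph{Case 2: $\log\n\gg\log Y$.} We apply Lemma 2.2 three times. First, $|\n|\ge|Y|^3$ on $\Delta_k$, and so $F=O(e^{-cY^3})$.

Secondly, $\log|\n|$ is positive and harmonic for $|\arg Y|<\pi/3$ and large $|Y|$. By Harnack's inequality, $|\n(Y)|\ge\n(|Y|)^c$ for $|\arg Y|\le\pi/4$, and $\log\n(cr)\asymp\log\n(r)$. Apply the lemma on the right half plane of the variable $Y^2$, with $Z=Y^2$. This gives $F=O(\exp(-Y_{k+1}^{2a}))$ for some $0<a<1$.

Thirdly, put $Y':=Y_{k+1}^a$. By Lemma 2.1 a), the right half plane of $Y'$ maps into the sector $|\arg Y|\le\pi/4$, and $dY/dY'$ is bounded there. In the variable $Y'$, the lift therefore satisfies $\bar\partial\tilde F=O(\exp(-c|Y'|^{1/a}))$. The lemma with $Z=Y'$ gives \eqref{e5}.

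This proves Theorem 1.8 for the ray. Finally take $\Delta=D_s$. All lifts on $D_s$ are holomorphic, so Lemma 2.4 gives (H$_s$). \eop

\section{Monomialization at a nonstandard point}

Fix a nonprincipal ultrapower ${}^*\R$ of $\R$, and extend all sets and functions to it. For its elements, $a\ll b$ means that $a/b$ is infinitesimal, and $\sim$ and $\asymp$ are understood accordingly. A \emph{pointed tower} is a tower together with a point $p$ which lies in ${}^*U$ for every $U\in\cF_s$. Asymptotic relations along $\cF_s$ then hold at $p$.

\head{Definition 3.1.} Let $k$ be a mobile level of a pointed tower.

a) Let $\phi\in\K_{k-1}(\C)$ be real and tend to $0$. Let $\q$ be a monomial with $\q\prec1\prec\p_k\q$, such that $(v_k-\phi)/\q$ is infinitesimal at $p$. The substitution $v_k=\phi+\q v_k'$ gives a new pointed tower. It has the same functions $Y_i$ and the same kinds of levels, a finer filter, and classes which contain the old ones. A \emph{refinement} is a finite succession of such substitutions.

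b) The level $k$ is \emph{generic} if the following holds in every refinement of the first $k-1$ levels. For every real $\phi\in\K_{k-1}(\C)$, the number $Y_k(p)-\phi(p)$ is infinite, and it is $\asymp\m(p)$ for some monomial $\m$ of level less than $k$. The pointed tower is generic if all its mobile levels are.

\medskip
Refinements of a generic tower are generic. The next lemma says that, up to any power of $1/Y_k$, a bounded function depends holomorphically on $v_{\ge k}$ over the lower levels.

\head{Lemma 3.2.} {\it Let $k$ be active, let $F\in\K_s(E)$ be bounded, and let $N\in\mathbb N$. Then there are $r>0$ and $G\in\K_{k-1}(H_r(E))$ with $F=G(v_{\ge k})+O(Y_k^{-N})$.}

\pf We first show that the germs $G(v_{\ge k})$, with $G\in\K_{k-1}(H_r(E))$ for some $r$, form a class. Rule (C1) is clear. Suppose that $G(v_{\ge k})$ has a limit. By Remark 1.9, the leading monomial of $G$ is $\preceq1$, and so $G$ has a limit in $H_r(E)$. After shrinking $r$, composition with $\Psi$ is holomorphic near this limit. This gives (C2).

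Let $\ell:=\ell(k)$. An argument $w$ with $\ell(w)<\ell$ has level less than $k$. So the class just described contains the generators of $\cS_{\ell-1}$. It also contains the $e^{\lambda Y_\ell}$. Now apply Theorem 1.8 d), using $Y_k\le e^{CY_\ell}$. \eop

\head{Proposition 3.3.} {\it Let $F\in\K_s(E)$ be a nonzero germ in a generic pointed tower. After a refinement we have $F=\m\,(e+o(1))$, with a monomial $\m$ and $e\in E\setminus\{0\}$.}

\pf We use induction on $s$; the case $s=0$ is trivial. Call $F$ \emph{prepared at $k$} if
\[
F=\m\,\big(b(v_{\ge k})+O(\delta_k)\big)
\]
with a convergent series $b\ne0$. By Theorem 1.8 c), $F$ is prepared at $1$, and we have to reach $k=s+1$. The same theorem shows that an element of $\K_{k-1}$ which tends to $0$ is $O(\delta_k)$. Hence refinements of the levels below $k$ preserve the above form.

Let $F$ be prepared at $k$. If $k$ is not mobile, then $F$ is prepared at $k+1$. Otherwise regard $b$ as a series in $v_k$ with coefficients in a space $E'=H_r(E)$ of functions of $v_{>k}$. Let $b_Nv_k^N$ be its first nonzero term. If $N=0$, then $F$ is prepared at $k+1$. So it suffices to lower $N$ when $N\ge1$.

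By Lemma 3.2 we can write
\[
F/\m=G(v_k)(v_{>k})+O(Y_k^{-N-1}),\qquad G\in\K_{k-1}(H_r(E')),
\]
after shrinking $r$. By Remark 1.9, $G\to b$. Choose a continuous linear form $\lambda$ on $E'$ with $\lambda(b_N)=1$. By Remark 1.6, $h:=\frac12(\lambda G+(\lambda G)^*)$ belongs to $\K_{k-1}(H_r(\C))$. The limit of $h^{(N-1)}$ has a simple zero at $0$. So $h^{(N-1)}$ has a zero $\phi\in\K_{k-1}(\C)$ which is real and tends to $0$. Put $G_n:=G^{(n)}(\phi)/n!\in\K_{k-1}(E')$. Then
\begin{equation}\label{e6}
G_N\to b_N,\qquad \Re\lambda(G_{N-1})=0 .
\end{equation}

Since level $k$ is generic, we have $(v_k-\phi)(p)\sim\gamma\,\q(p)$, with a real $\gamma\ne0$ and a monomial $\q$ such that $\q\prec1\prec\p_k\q$. In particular $1/Y_k=O(\q)$. By the inductive hypothesis we can refine the first $k-1$ levels so that each of $G_0,\dots,G_N$ is zero or of the form $\m_n(e_n+O(\delta_k))$ with $e_n\neq0$. Then we make the refinement $v_k=\phi+\q\,(\gamma+v_k')$.

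Let $\m'$ be the largest of the monomials $\m_n\q^n$; thus $\m'\succeq\q^N$. Taylor's formula gives
\[
F=\m\m'\,\big(P(\gamma+v_k')(v_{>k})+O(\delta_k)\big),\qquad P(x):=\sum_{\m_n\q^n=\m'}e_nx^n .
\]
The polynomial $P$ is nonzero and has degree at most $N$. Suppose that it vanishes to order $N$ at $\gamma$. Then $P=b_N(x-\gamma)^N$, so $e_{N-1}=-N\gamma b_N$ and $\Re\lambda(e_{N-1})\ne0$. This contradicts \eqref{e6}. Hence $F$ is again prepared at $k$, with a smaller $N$. \eop

\medskip
In particular, if $F(p)-e$ is infinitesimal, then $F\to e$ after a refinement.

\head{Proposition 3.4.} {\it Given finitely many elements of ${}^*\R$, there is a generic pointed tower such that each of them differs by a finite amount from a real linear combination of the $Y_k(p)$ with $k$ active.}

\pf Take a given element of largest magnitude, subtract real multiples of it from the others, and repeat. This yields positive infinite elements $X_1\ll\dots\ll X_m$ which span the given ones modulo finite elements.

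Consider all pointed towers whose active levels take, in order, the values $X_1,\dots,X_i$ at $p$ up to finite errors, for some $i\le m$. The tower of height $0$ is one of them. To such a tower attach the word $\tau\in\{0,1,2\}^m$ defined as follows. We put $\tau_i=2$ if $X_i$ corresponds to a bound level, $\tau_i=1$ if it corresponds to a mobile level, and $\tau_i=0$ if it does not occur. Choose a tower whose word is lexicographically largest. We show by induction on $i$ that $\tau_i\ne0$, and that the level of $X_i$ is generic if $\tau_i=1$.

Let $T$ be the part of the tower formed by the levels with $Y_j(p)\ll X_i$. It is generic by the inductive hypothesis. Assume that $\tau_i<2$. Let $\phi$ be a real element of the class of a refinement of $T$. By Proposition 3.3 we may assume that $\phi$ is zero or asymptotic to a nonzero multiple of a monomial. Put $d:=X_i-\phi(p)$.

If $d$ were finite, we could add the bound level $\phi$ on top of $T$. This would give a larger word.

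Suppose next that $d$ is infinite and is not $\asymp\m(p)$ for any monomial $\m$ of $T$. Then $|\phi(p)|\gg X_i$ is impossible, so $d=O(X_i)$. Subtracting real multiples of the $Y_j(p)$ from $\log|d|$, from the top down, we obtain
\[
d=\pm\m(p)\,e^{\pm Z}.
\]
Here $Z$ is positive and infinite, it is not $\asymp Y_j(p)$ for any level $j$ of $T$, and $Z=O(\log X_i)\ll X_i$.

Insert into $T$ a free level $Y'$ with value $Z$, at the position given by its size. The new filter maps into the old one. So the old classes embed in the new ones, and the old levels keep their kinds. The function $\phi\pm\m e^{\pm Y'}$ has the value $X_i$ at the new point. It is asymptotic to a positive multiple of a monomial, because $\m e^{\pm Y'}$ is not a monomial of $T$. Adding it as a bound level again gives a larger word.

Hence $d$ is always infinite and comparable with a monomial. If $\tau_i=1$, this is genericity. If $\tau_i=0$, the choice $\phi=0$ gives $X_i\sim c\,\n(p)$ for a monomial $\n$. Adding the mobile level $c\n+\n v$ on top of $T$ would then give a larger word. \eop

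\section{O-minimality}

Put $\theta(x):=x/\sqrt{1+x^2}$. Let $\mathcal B$ be the smallest family of functions $\R^n\to\R$, $n\in\mathbb N$, which is closed under composition and contains
\begin{itemize}
\item the real polynomials, $\exp$ and $(1+x^2)^{-1/2}$;
\item the functions $\varphi(\theta(x_1),\dots,\theta(x_n))$, with $\varphi$ analytic near $[-1,1]^n$;
\item the real and imaginary parts of $f^{(n)}(R+x^2+iR'\theta(y))$, with $n\ge0$ and $f,R,R'$ as in Definition 1.3.
\end{itemize}
These functions are total and analytic, and $\mathcal B$ is closed under partial derivatives. The expansion of the real field by $\mathcal B$ has the same definable sets as $\RDS$.

\head{Proposition 4.1.} {\it A system of $n$ equations from $\mathcal B$ in $n$ unknowns has finitely many nonsingular solutions.}

\pf Otherwise the system has a nonsingular solution $x^*\in{}^*\R^n\setminus\R^n$. We introduce new unknowns for all subterms, which preserves nonsingularity. We may then assume that the system is $G=0$, where each equation is either polynomial or equates an unknown with one of the following functions of other unknowns:
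\begin{itemize}
\item the exponential;
\item a function $\varphi$ as above, with the argument at $x^*$ lying in the cube;
\item $\Re f^{(n)}(x_1+ix_2)$ or $\Im f^{(n)}(x_1+ix_2)$, with the argument at $x^*$ lying in the half-strip.
\end{itemize}
So $G$ is holomorphic on a complex polydisc of some standard radius around $x^*$. Choose an infinite $B\in{}^*\R$ which bounds $|x^*|$, $\|G'(x^*)^{-1}\|$ and the values of $|G|$ on this polydisc. Apply Proposition 3.4 to $B^{10}$, the $x_i^*$ and the $B^{10}x_i^*$.

There is a vector $x^0$ of real affine combinations of the active $Y_k$ such that $x^*-x^0(p)$ is infinitesimal. For small $r$, the function $u\mapsto G(x^0+u)$ belongs to $\K_s(H_r(\C^n))$. Indeed, $e^{x_i^0}$ is a constant times a monomial, and $x_i^0$ is constant if $x_i^*$ is finite. The remaining terms are obtained from $f[w]$ and $f^*[w]$, for arguments $w$, by continuous linear maps.

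There are also real linear combinations $a$ and $b_i$ of the active $Y_k$ with $a(p)=B^{10}+O(1)$ and $b_i(p)=B^{10}x_i^*+O(1)$. Put $x^1:=b/a\in\K_s(\C^n)$. Then $x^*-x^1(p)=O(B^{-9})$. After a refinement we have $x^1-x^0\to0$, and $\det G'(x^1)$ is asymptotic to a nonzero multiple of a monomial. Let $\m$ be a monomial with $\m\asymp a^{-1/2}$. The function
\[
H(z):=\m^{-1}\,G'(x^1)^{-1}\,G(x^1+\m z)
\]
belongs to $\K_s(H_1(\C^n))$. At $p$ we have $\m\asymp B^{-5}$, $G(x^1)=O(B^{-8})$ and $G'(x^1)^{-1}=O(B)$. Cauchy's estimates therefore give $H(z)=z+O(B^{-2})$ at $p$, uniformly in $z$.

After another refinement, $H$ tends to the identity. So $H$ has a zero $z\in\K_s(\C^n)$ which tends to $0$. The function $\chi:=x^1+\m z$ satisfies $G(\chi)=0$ on some connected open set $U\in\cF_s$. At $p$, the map $H$ has only one infinitesimal zero, and $(x^*-x^1(p))/\m(p)$ is such a zero. Hence $\chi(p)=x^*$.

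By transfer, $G'(\chi)$ is invertible on a nonempty open subset of $U$. On this subset $d\chi=0$. So $\chi$ is constant on $U$, and $x^*\in\R^n$. This is a contradiction. \eop

\head{Lemma 4.2.} {\it Let $G(x,a)$ be an $n$-tuple from $\mathcal B$, with $x\in\R^n$ and $a\in\R^m$. The number of nonsingular solutions of $G(\cdot,a)=0$ is bounded independently of $a$.}

\pf We use induction on $m$; the case $m=0$ is Proposition 4.1. After adding an unknown $z$ and the equation $z\det\partial_xG=1$, we may assume that all solutions are nonsingular. Write $a=(a',a_m)$. For fixed $a'$, the equations define a closed smooth curve $\Gamma_{a'}$ in the variables $(x,a_m)$. The function $a_m$ has no critical point on this curve, so it is injective on each component. Hence the number of solutions is at most the number of components of $\Gamma_{a'}$.

The maximal minors of $\partial_{(x,a_m)}G$ form a tangent field $V$ of $\Gamma_{a'}$. It has no zeros, and its entries lie in $\mathcal B$. The function $\langle V,(x,a_m)-y\rangle$ is a submersion in $y\in\R^{n+1}$. By the theorems of Sard and Fubini, we can fix one $y$ such that, for almost all $a'$, this function has only simple zeros on $\Gamma_{a'}$.

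Every component of $\Gamma_{a'}$ contains such a zero, namely a point nearest to $y$. These zeros are nonsingular solutions of a square system with the $m-1$ parameters $a'$. So the inductive hypothesis gives a bound for almost all $a$. Nonsingular solutions persist under small changes of $a$, and therefore the bound holds for all $a$. \eop

\head{Proof of Theorem B:}

A quantifier-free definable family is a projection of a family of sets $Z_a=\{x:P(x,a)=0\}$, with $P\in\mathcal B$ and $P\ge0$. Suppose that $Z_a$ has at least $m$ components. Choose points in $m$ of them, and choose $R\geq1$ such that these points have norm less than $R/3$.

The compact set $Z_a\cap\{|x|\le R\}$ splits into $m$ disjoint compact sets, each containing one of the points. Take disjoint compact neighbourhoods of these sets in the ball $\{|x|\le R\}$. For small $y$ and small $\ve>0$, the function $P/\ve+|x-y|^2$ attains its minimum over each neighbourhood at an interior point. For generic $y$, all its critical points are nondegenerate. So Lemma 4.2, with the parameters $(a,\ve,y)$, bounds $m$ independently of $a$. Wilkie's theorem now shows that $\RDS$ is o-minimal. \eop

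\section{Riemann maps and Dirichlet solutions on semianalytic domains}

From now on, `definable' means definable in $\RDS$. We begin with cusps. Let $\gamma(x)=ax^{k+1}+\cdots$ be a real convergent power series with $a>0$ and $k\ge1$. Consider the germs at $0$ of
\[
\Gamma_1:=\R_{>0},\qquad\Gamma_2:=\{x+i\gamma(x):x>0\},\qquad\Lambda:=\{x+iy:x>0,\ 0<y<\gamma(x)\}.
\]

\head{Lemma 5.1.} {\it Let $B$ be holomorphic at $0$ and real on $\Gamma_2$. There is a holomorphic function $K_B$ on the germ of a sector around $\Gamma_1$ with the following properties. Its restriction to $\Lambda$ is definable, $\Im K_B$ is bounded on $\Lambda$, and
\[
\Im K_B=0\ \text{ on }\Gamma_1,\qquad \Im K_B=B\ \text{ on }\Gamma_2 .
\]
For $B=-\pi$, the function $e^{-K_B}$ maps $\Lambda$ conformally onto the germ of $\HH$ at $0$.}

\pf Let $\sigma$ be the Schwarz reflection in $\Gamma_2$, and put $h(z):=\sigma(\bar z)=z+2iaz^{k+1}+\cdots$. Then $h^*=h^{-1}$ and $B^*=B\circ h$. Hence the equation
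\begin{equation}\label{e7}
K\circ h-K=2i\,B\circ h
\end{equation}
is invariant under $K\mapsto K^*$. We have $h^n-z^n=2ian\,z^{n+k}+\cdots$ for the $n$-th power, $n\ne0$, and $\log h-\log z=2iaz^k+\cdots$. So \eqref{e7} has a unique formal solution of the form
\[
\sum_{j=1}^ka_jz^{-j}+\rho\log z+\sum_{n\ge1}b_nz^n .
\]
By uniqueness, its coefficients are real.

For $B=-\pi$ we have $a_k=\pi/(ka)>0$. We take the polar part of this particular solution as a new variable $w$. Then $z$ is a real convergent power series in $w^{-1/k}$, and $h$ becomes $w\mapsto w-2\pi i+o(1)$. On $\Lambda$, the imaginary part of $w$ is bounded.

We recall the classical construction of sectorial solutions (see [20] and [8, \S21]). Consider the sector $|\arg w-\nu\pi-\frac\pi2|<\frac{7\pi}8$, with $|w|$ large. Use forward orbits of $h$ if $\nu$ is odd, and backward orbits if $\nu$ is even. The $n$-th point of such an orbit has modulus at least $c(|w|+n)$ in the variable $w$. Truncate the formal solution at a high order, and sum the error in \eqref{e7} along the orbits. This gives a solution $K_\nu$ on the sector which has the formal solution as its asymptotic expansion. It is the only such solution, since the difference of two of them is constant along orbits and tends to $0$. In particular $K_{-1}=K_0^*$.

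Write $U_\nu$ for $K_\nu$ in the case $B=-\pi$. Let $g_\nu(w)\in\C^2$ be the pair $(U_\nu,K_\nu)$ with the polar and logarithmic parts removed. As functions of $z$, the $g_\nu$ are periodic in $\nu$, and $g_{-1}=g_0^*$.

On the overlap of two consecutive sectors, $g_\nu-g_{\nu-1}$ is $h$-invariant and tends to $0$. So it is a $2\pi i$-periodic function of $U_{\nu-1}$, and
\[
g_\nu-g_{\nu-1}=P_\nu\big(\exp(-(-1)^\nu U_{\nu-1})\big)
\]
with a convergent power series $P_\nu$ vanishing at $0$. This gives (S1).

For $\nu=0$, the formula continues $g_0$ to the lower half of $Q$. There $g_0-g_{-1}=O(e^{-\Re w/2})$, which gives (S2). Conjugating the formula yields $g_0^*=g_0+P_0^*(e^{-U_0})$. The function $e^{-U_0}$ is the product of $w^{\rho/k}e^{-w}$, with the $\rho$ belonging to $B=-\pi$, and of a function which is holomorphic in $w^{-1/k}$ and $g_0$. This gives (S3). So $g_0$ is a Stokes function.

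Put $K_B:=\frac12(K_0+K_{-1})$. It is definable on $\Lambda$, it is real on $\Gamma_1$, and it solves \eqref{e7}. For $z\in\Gamma_2$ we have $z=h(\bar z)$, and so $K_B(z)-\overline{K_B(z)}=2iB(z)$. Since $K_B'=O(z^{-k-1})$, the function $\Im K_B$ is bounded on $\Lambda$.

For $B=-\pi$ we have $dK_B/dw\to1$, so $K_B$ is univalent far out in a sector around the positive $w$-axis. By its boundary values, it maps $\Lambda$ onto the germ at $+\infty$ of the strip $\{-\pi<\Im w<0\}$. \eop

\head{Proposition 5.2.} {\it Let $\Omega$ be a semianalytic domain, and let $\Lambda$ be a component of its germ at a non-isolated boundary point. There is a definable conformal map $\Theta$ from a half-disc $\HH\cap\{|z|<r\}$ onto a representative of $\Lambda$. It extends continuously to the diameter, which it maps into $\partial\Omega$.}

\pf Let the point be $0$. Parametrize the two half-branches which bound $\Lambda$ as $t^{m_i}\varphi_i(t)$, with $\varphi_i$ analytic and $\varphi_i(0)\ne0$. Let $m\ge4$ be a multiple of $m_1$ and $m_2$. A branch of $z^{1/m}$ on $\Lambda$ turns the half-branches into the arcs $\tau\,\varphi_i(\tau^{m/m_i})^{1/m}$. These are regular analytic arcs, and the angle between them is at most $\pi/2$. Since $z\mapsto z^m$ is semialgebraic, it suffices to treat this situation.

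If the angle is positive, represent $\Lambda$ by a small semianalytic Jordan domain, and let $\Theta$ be a Riemann map from $\HH$ onto it with $\Theta(0)=0$. By (K1), $\Theta(e^{-w})$ is a Dulac function. So $\Theta$ is definable near $0$.

If the angle is $0$, we straighten one of the arcs by an analytic change of coordinates. This leads to the situation of Lemma 5.1, and we let $\Theta$ be the inverse of $e^{-K_{-\pi}}$. \eop

\head{Proof of Theorem A:}

Let $F$ map $\Omega$ conformally onto the unit disc. The closure of $\Omega$ in the Riemann sphere is compact, so it suffices to show that $F$ is definable near each of its points. At interior points $F$ is analytic.

No boundary point is isolated, because $\Omega\ne\C$ is simply connected. At a boundary point, let $\Lambda$ be one of the finitely many components of the germ of $\Omega$; at $\infty$ we use the coordinate $1/z$. Take $\Theta$ from Proposition 5.2. The modulus of $F\circ\Theta$ tends to $1$ along the diameter. By the reflection principle, $F\circ\Theta$ extends holomorphically to a neighbourhood of $0$. So $F=(F\circ\Theta)\circ\Theta^{-1}$ is definable on $\Lambda$. The other Riemann maps are obtained by inversion and by M\"obius transformations. \eop

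\head{Proof of Theorem C:}

Let $u$ be the Dirichlet solution. As before, it suffices to consider one component $\Lambda$ of the germ at a boundary point. In the proof of Proposition 5.2, choose $m$ so divisible that the boundary values on the two arcs become convergent power series in $\tau$. We look for a definable bounded harmonic function $u_0$ on $\Lambda$ with the same boundary values on the arcs.

If the angle is positive, (K2) provides $u_0$. At a cusp, the values on $\Gamma_1$ are those of a real convergent power series $B_1$. After subtracting $\Re B_1$, the values on $\Gamma_2$ are those of a holomorphic germ $B$ which is real on $\Gamma_2$. We take $u_0:=\Re B_1+\Im K_B$.

The function $(u-u_0)\circ\Theta$ is bounded and harmonic on a half-disc. It vanishes on the diameter, except possibly at $0$. By reflection and removal of the singularity, it extends harmonically to a disc. Hence $u$ is definable on $\Lambda$. \eop

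\head{Corollary 5.3.} {\it The following are definable in $\RDS$:
\begin{itemize}
\item[a)] every biholomorphic map between simply connected, globally semianalytic proper subdomains of $\C$;
\item[b)] the Green function, with a fixed pole, of a bounded semianalytic domain.
\end{itemize}}

\pf Part a) follows from Theorem A. For b), add the finitely many isolated boundary points to the domain, and apply Theorem C to the boundary function $\log|z-z_0|$, where $z_0$ is the pole. \eop

\head{Remark 5.4.} The structure $\RDS$ does not depend on the domain, but the theorems concern one domain at a time. We do not know whether the Riemann maps of a semianalytic family of domains form a definable family in some o-minimal structure.

\begin{thebibliography}{99}
\bibitem{1} P. Ahern and X. Gong, A complete classification for pairs of real analytic curves in the complex plane with tangential intersection, \emph{J. Dyn. Control Syst.} 11 (2005), 1--71.
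\bibitem{2} E. Bierstone and P. Milman, Semianalytic and subanalytic sets, \emph{Publ. Math. IH\'ES} 67 (1988), 5--42.
\bibitem{3} L. van den Dries and C. Miller, Geometric categories and o-minimal structures, \emph{Duke Math. J.} 84 (1996), 497--540.
\bibitem{4} L. van den Dries and P. Speissegger, The field of reals with multisummable series and the exponential function, \emph{Proc. London Math. Soc.} 81 (2000), 513--565.
\bibitem{5} J. \'Ecalle, \emph{Introduction aux fonctions analysables et preuve constructive de la conjecture de Dulac}, Hermann, Paris, 1992.
\bibitem{6} Z. Galal, T. Kaiser and P. Speissegger, Ilyashenko algebras based on transserial asymptotic expansions, \emph{Adv. Math.} 367 (2020), 107095.
\bibitem{7} Yu. Ilyashenko, \emph{Finiteness theorems for limit cycles}, Amer. Math. Soc., 1991.
\bibitem{8} Yu. Ilyashenko and S. Yakovenko, \emph{Lectures on analytic differential equations}, Amer. Math. Soc., 2008.
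\bibitem{9} T. Kaiser, The Riemann mapping theorem for semianalytic domains and o-minimality, \emph{Proc. London Math. Soc.} 98 (2009), 427--444.
\bibitem{10} T. Kaiser, The Dirichlet problem in the plane with semianalytic raw data, quasi analyticity, and o-minimal structure, \emph{Duke Math. J.} 147 (2009), 285--314.
\bibitem{11} T. Kaiser and S. Lehner, Asymptotic behaviour of the Riemann mapping function at analytic cusps, arXiv:1603.02875.
\bibitem{12} T. Kaiser, J.-P. Rolin and P. Speissegger, Transition maps at non-resonant hyperbolic singularities are o-minimal, \emph{J. reine angew. Math.} 636 (2009), 1--45.
\bibitem{13} A. Khovanskii, \emph{Fewnomials}, Amer. Math. Soc., 1991.
\bibitem{14} B. Malgrange and J.-P. Ramis, Fonctions multisommables, \emph{Ann. Inst. Fourier} 42 (1992), 353--368.
\bibitem{15} OpenAI, Uniform bounds for planar polynomial limit cycles, preprint, September 2026, github.com/openai/math.
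\bibitem{16} A. Padgett and P. Speissegger, Definability of complex functions in o-minimal structures, arXiv:2506.15119.
\bibitem{17} J.-P. Rolin, P. Speissegger and A. J. Wilkie, Quasianalytic Denjoy--Carleman classes and o-minimality, \emph{J. Amer. Math. Soc.} 16 (2003), 751--777.
\bibitem{18} P. Speissegger, Quasianalytic Ilyashenko algebras, \emph{Canad. J. Math.} 70 (2018), 218--240.
\bibitem{19} P. Speissegger, Hilbert's 16th problem and o-minimality, arXiv:2612.38233.
\bibitem{20} S. M. Voronin, Analytic classification of germs of conformal mappings $(\C,0)\to(\C,0)$ with identity linear part, \emph{Funct. Anal. Appl.} 15 (1981), 1--13.
\bibitem{21} A. J. Wilkie, A theorem of the complement and some new o-minimal structures, \emph{Selecta Math.} 5 (1999), 397--421.
\end{thebibliography}

\end{document}
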